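\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{exmp}[equation]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathrm K}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\KKO}{\mathrm{KKO}}
\newcommand{\RKKO}{\mathrm{RKKO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Cl}{\mathrm C\ell}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\uE}{\underline E}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
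\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}

\title[Stable positive scalar curvature]{Stable positive scalar curvature and twisted equivariant $\KO$-homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which closed manifolds admit positive scalar curvature after multiplication by a power of the Bott manifold, with no assumption on orientability, spin structures or the fundamental group. When the universal cover is spin, the only obstruction is the Dirac class in the twisted equivariant $\KO$-homology of the classifying space for proper actions. This extends the criterion recently obtained for spin manifolds by Ma--Wang--Xie--Yu--Zhu. As a consequence, the twisted form of the stable Gromov--Lawson--Rosenberg conjecture holds whenever the assembly map is injective, for instance for finite, amenable and hyperbolic groups.
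\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The existence problem for metrics of positive scalar curvature (psc) has seen rapid progress in recent months. The obstructions given by the Dirac operator are $8$-periodic, and this led Rosenberg and Stolz \cite{RS95} to pose the problem in a stable form. Let $B$ be a Bott manifold, that is, a closed simply connected spin $8$-manifold with $\hat A(B)=1$. A closed manifold $M$ is \emph{stably psc} if $M\times B^k$ has a psc metric for some $k\ge0$. Their conjecture says that a spin manifold with fundamental group $\Gamma$ is stably psc if and only if its index in $\KO_*(C^*\Gamma)$ vanishes. They prove it for finite $\Gamma$, and Stolz \cite{Sto02} outlines a proof when the Baum--Connes assembly map is injective. Building on a deformation of metrics introduced in \cite{OAI26}, Ma, Wang, Xie, Yu and Zhu \cite{MWXYZ} have now solved the stable problem for all spin manifolds: $M$ is stably psc if and only if its Dirac class vanishes in $\KO_*^\Gamma(\uE\Gamma)$.

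The Dirac operator is available as soon as the universal cover of $M$ is spin. In this case the deck transformations may reverse the orientation, and they act on spinors only projectively. These defects are recorded by a \emph{twist} $\tau$, which consists of a character and a central extension of $\Gamma$. The corresponding index is due to Rosenberg \cite{Ros83} and Stolz \cite{Sto98}, and the conjecture has a twisted form (see Section 5 of \cite{RS01} and Section 2.3 of \cite{HJ20} for the background). Much less is known here. There are existence theorems for special groups, as in \cite{BR21}. For general groups, Theorem 1.1 of \cite{MWXYZ} gives the vanishing of the higher $\hat A$-genera of an oriented psc manifold with spin universal cover. This is a rational obstruction, and the integral criterion of that paper requires $M$ itself to be spin.

In this paper we solve the stable problem for all closed manifolds. In Section \ref{sec:2} we attach to a closed connected $n$-manifold $M$ with spin universal cover a class $\kappa(M)$ in a twisted equivariant $\KO$-homology group $\K_n^\tau(\uE\Gamma)$. Our main result (Theorem \ref{thm:main}) is the equivalence
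\[
M\text{ is stably psc}\quad\Longleftrightarrow\quad\kappa(M)=0 .
\]
The remaining manifolds, whose universal cover is not spin, are always stably psc by a standard bordism argument.

Sections \ref{sec:3} and \ref{sec:4} prove the implication from left to right. The strategy is that of \cite{OAI26} and \cite{MWXYZ}, which has roots in the use of Jang's equation by Schoen and Yau \cite{SY81}. One enlarges the metric in the gradient direction of one function at a time, controls a weighted scalar curvature, and considers a family index over a parameter manifold. We give a complete proof of the deformation in the form we need, with a loss which is logarithmic in the number of functions (Theorem \ref{thm:deform}). Finite subgroups are treated in \cite{MWXYZ} by the completion theorem. We instead deform only functions that are invariant under the stabilizer of the parameter. The resulting family is equivariant for the proper action, so that it applies to every twist.

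The converse occupies Sections \ref{sec:5} and \ref{sec:6}. It follows the plan of Stolz's argument in the spin case (\cite{Sto02}, with details in Appendix D of \cite{MWXYZ}). The twisted case belongs to the programme of \cite{Sto98}, but we know of no written proof. The first ingredient is a twisted Hopkins--Hovey theorem. It is announced in \cite{HJ20} as an application of the twisted Anderson--Brown--Peterson splitting, and we deduce it directly from the untwisted theorem. The second is a description of the kernel of $\K_*^\tau(E\Gamma)\to\K_*^\tau(\uE\Gamma)$ by psc manifolds (Theorem \ref{thm:kernel}). We end with the application to the twisted stable conjecture (Corollary \ref{cor:GLR}).

\subsection*{Notations}
The following conventions are in force.
\begin{itemize}
\item A $\Gamma$-complex is a $\Gamma$-CW complex for a countable discrete group $\Gamma$. It is finite if it has finitely many orbits of cells. We write $E_\F$ for the universal space of a family $\F$ of subgroups, and $E\Gamma$, $\uE\Gamma$ for the universal free and proper spaces. If a map $A\to X$ is understood, the pair $(X,A)$ is formed with its mapping cylinder.
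\item For a proper $G$-complex $X$, the group $\KO^G_*(X)$ is the direct limit of Kasparov's groups $\KKO_*^G(C_0(Z),\R)$ over finite subcomplexes $Z$. We use its standard structure (\cite{Kas88}, \cite{Luc02}): exact sequences, external products, cap products with $G$-vector bundles, Thom isomorphisms, and induction along homomorphisms whose kernel acts freely. Dirac classes are compatible with these operations.
\item We write $\beta\in\KO_8$ for the index of $B$. It is invertible in $\KO_*$.
\item We use the sign convention $\Delta=\dv\nabla$, and we put $\dv_\omega\xi:=\dv\xi+d\omega(\xi)$ for a function $\omega$.
\end{itemize}

\section{Twists and twisted $\KO$-homology}\label{sec:2}

This section sets up the invariant $\kappa(M)$. We state the main theorem first and give the definitions afterwards.

\begin{thm}\label{thm:main}
Let $M$ be a closed connected $n$-manifold with fundamental group $\Gamma$.
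\begin{enumerate}
\item Suppose that the universal cover of $M$ is spin, and let $\tau=\tau(M)$. Then $M$ is stably psc if and only if $\kappa(M)=0$ in $\K^\tau_n(\uE\Gamma)$.
\item If the universal cover of $M$ is not spin, then $M\times B$ has a psc metric.
\end{enumerate}
\end{thm}

Up to conventions, the next notion is that of a supergroup in \cite{Sto98}.

\begin{defn}
A \emph{twist} of $\Gamma$ is a pair $\tau=(G,w)$ consisting of a central extension $1\to\{1,c\}\to G\to\Gamma\to1$ by $\Z/2$ and a homomorphism $w\colon\Gamma\to\{\pm1\}$. Let $\sigma$ be the real line on which $\Gamma$ acts by $w$. A \emph{$\tau$-manifold} is a manifold $W$, possibly with boundary, with a proper cocompact $\Gamma$-action and a $G$-equivariant spin structure on $TW\oplus\sigma$ on which $c$ acts as $-1$.
\end{defn}

\begin{exmp}
Let $M$ be as in Theorem \ref{thm:main} (1), and let $w$ be its orientation character. Then $\Gamma$ preserves the orientation of $T\widetilde M\oplus\sigma$. Since $\widetilde M$ is simply connected, each element of $\Gamma$ has exactly two lifts to a given spin structure on this bundle. These lifts form a group $G$. We put $\tau(M):=(G,w)$, so that $\widetilde M$ is a $\tau(M)$-manifold.
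\end{exmp}

The element $c$ acts trivially on a $\Gamma$-space. Hence its eigenspaces split the $G$-equivariant $\KO$-homology of such a space into two summands, which we denote by the superscripts $\pm$. The summand $+$ is the $\Gamma$-equivariant $\KO$-homology.

\begin{defn}
For a pair of proper $\Gamma$-complexes, we put
\[
\K_n^\tau(X,A):=\KO^G_{n+1}\bigl((X,A)\times(D\sigma,S\sigma)\bigr)^- ,
\]
where $D$ and $S$ stand for the unit disc and the unit sphere. For an $n$-dimensional $\tau$-manifold $W$, let $[W]\in\K_n^\tau(W,\partial W)$ be the Dirac class of $W\times D\sigma$. We define $\kappa(M)$ to be the image of $[\widetilde M]$ in $\K_n^\tau(\uE\Gamma)$.
\end{defn}

This is a homology theory with values in $\KO_*$-modules. For a subgroup $H$ with the restricted twist $\tau_H$, we have $\K^\tau_*(\Gamma\times_HX)=\K_*^{\tau_H}(X)$. Note also that
\begin{equation}\label{eq:bott}
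\tau(M\times B)=\tau(M),\qquad\kappa(M\times B)=\beta\,\kappa(M).
\end{equation}

We use the following theorem of L\"uck and Oliver in both halves of the proof.

\begin{lem}[Section 2 of \cite{LO01}]\label{lem:LO}
Over a finite proper $\Gamma$-complex there is a real $\Gamma$-vector bundle of constant positive rank whose fiber at each point is a multiple of the regular representation of the stabilizer.
\end{lem}

\section{Deformation of weighted metrics}\label{sec:3}

In this section $(W,g_0)$ is a complete $n$-manifold of bounded geometry, and spin structures play no role. Let $C_b^\infty$ denote the Fr\'echet space of functions or tensors which are bounded together with all their covariant derivatives. A \emph{weighted metric} is a pair $(g,\omega)$ of a metric $g\ge g_0$ and a function $\omega$, both in $C_b^\infty$. Its weighted scalar curvature is
\[
S(g,\omega):=\Scal_g-2\Delta_g\omega-|d\omega|_g^2 .
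\]

\begin{thm}\label{thm:deform}
Let $q\ge8$ and $L,\delta,\varepsilon>0$. To any functions $f_1,\dots,f_q\in C_b^\infty$ with $|df_i|_{g_0}\le L$ one can assign a weighted metric $(g,\omega)$ and functions $u_1,\dots,u_q\in C_b^\infty$ such that
\[
|u_i-f_i|\le\delta,\qquad|du_i|_g\le\varepsilon,\qquad S(g,\omega)\ge\Scal_{g_0}-3600(n+1)\frac{L^2\log q}{\delta^2}.
\]
The assignment is continuous in $C_b^\infty$ and commutes with the isometries of $g_0$.
\end{thm}

Put $\eta:=q^{-1/2}$, $\lambda:=\log(1/\eta)>1$ and $a:=1-1/\lambda$. Choose a smooth function $\Psi$ on $[0,\infty)$ such that
\[
\Psi(0)=0,\qquad0<\Psi'\le4,\qquad\Psi'=\eta^2\text{ on }[0,\tfrac19],\qquad\Psi'=4\text{ on }[\tfrac14,\infty).
\]
Then $1+\Psi(t)\ge4t$. Given a weighted metric $(g,\omega)$ and $u\in C_b^\infty$, we put $r:=|du|_g$ and
\begin{gather*}
\theta:=(1+\Psi(r^2))^{-1/2},\qquad\varphi:=(1-\theta^2)^{1/2},\qquad\rho:=(\varphi^2+\eta^2)^{a/2},\\
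\xi:=\frac{\varphi}{r}\nabla u,\qquad g_u:=g+\frac{\Psi(r^2)}{r^2}\,du^2,\qquad\omega_u:=\omega+\log\theta .
\end{gather*}
Since $\Psi$ is linear near $0$, the objects $\theta,\rho,\xi,g_u,\omega_u$ are smooth also where $du=0$. The pair $(g_u,\omega_u)$ is a weighted metric, and
\begin{equation}\label{eq:basic}
g_u^{-1}=g^{-1}-\xi\otimes\xi,\qquad|du|_{g_u}=r\theta\le\tfrac12,\qquad e^{\omega_u}\mathrm{vol}_{g_u}=e^\omega\mathrm{vol}_g .
\end{equation}

\begin{lem}\label{lem:curv}
On the set where $du\neq0$, let $\nu:=\nabla u/r$. There we have
\[
S(g_u,\omega_u)-S(g,\omega)\ge(\dv_\omega\xi)^2+2\xi(\dv_\omega\xi)+(\nu\varphi)^2 .
\]
\end{lem}
\begin{proof}
Locally $g=N^2du^2+g^T$, where $N=1/r$ and $g^T$ is the metric of the level sets. Let $A$ be their second fundamental form. The Gauss and Riccati equations and the splitting of the Laplacian read
\begin{align*}
\Scal_g&=\Scal^T-2N^{-1}\Delta^TN-|A|^2-(\tr A)^2-2\nu(\tr A),\\
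\Delta\omega&=\Delta^T\omega+\langle\nabla^T\log N,\nabla^T\omega\rangle+\nu\nu\omega+(\tr A)\,\nu\omega .
\end{align*}
For a function $\psi$, put $T(\psi):=(\dv_\omega\psi\nu)^2+2\psi\,\nu(\dv_\omega\psi\nu)$. With $\zeta:=\omega+\log N$, we obtain
\[
S(g,\omega)=\Scal^T-2\Delta^T\zeta-|\nabla^T\zeta|^2-|\nabla^T\log N|^2-|A|^2-T(1).
\]
Passing to $(g_u,\omega_u)$ preserves $g^T$, $\zeta$ and the weighted measure. It replaces $N,\nu,A$ by $N/\theta,\theta\nu,\theta A$. Hence the left hand side of the lemma equals
\[
\bigl(|\nabla^T\log r|^2-|\nabla^T\log(r\theta)|^2\bigr)+\varphi^2|A|^2+T(1)-T(\theta).
\]
The first term is nonnegative, because
\[
\frac{d\log(r\theta)}{d\log r}=1-\frac{r^2\Psi'(r^2)}{1+\Psi(r^2)}\in[0,1].
\]
Expanding the definition of $T$ gives
\[
T(\psi)=\psi^2T(1)+2(\dv_\omega\nu)\,\nu(\psi^2)+\nu\nu(\psi^2)-(\nu\psi)^2 .
\]
As $\theta^2+\varphi^2=1$, it follows that $T(1)-T(\theta)=T(\varphi)+(\nu\varphi)^2+(\nu\theta)^2$. This proves the lemma, since $\xi=\varphi\nu$.
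\end{proof}

We choose $u$ by prescribing $\dv_\omega\xi$. On the interval $(-\delta,\delta)$, let
\begin{equation}\label{eq:h}
h(s):=\frac{\pi\lambda}{\delta}\tan\frac{\pi s}{2\delta},\qquad\text{so that}\qquad2h'=\frac{\pi^2\lambda}{\delta^2}+\frac{h^2}{\lambda}.
\end{equation}

\begin{lem}\label{lem:pde}
Let $(g,\omega)$ be a weighted metric and let $f\in C_b^\infty$ satisfy $|df|_g\le1$. Then the equation
\begin{equation}\label{eq:pde}
\dv_\omega\xi=\rho\cdot h(u-f)
\end{equation}
has a unique solution $u\in C_b^\infty$ with $\sup|u-f|<\delta$. It depends continuously on $(g,\omega,f)$.
\end{lem}
\begin{proof}
We have $\nabla\xi=P\circ\nabla^2u$, where $P=P(\nabla u)$ is symmetric with the eigenvalues $\varphi/r$ and $d\varphi/dr$. Both are positive, and both equal $\eta$ at $r=0$. Thus \eqref{eq:pde} is the quasilinear equation
\[
\tr(P\nabla^2u)+d\omega(\xi)=\rho\cdot h(u-f),
\]
which is uniformly elliptic as long as $r$ is bounded. The zeroth order coefficient of its linearization is $-\rho h'\le-c_0$, where $c_0:=\eta h'(0)>0$.

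We use Omori's maximum principle \cite{Omo67}: a bounded $C^2$ function $v$ tends to its supremum along a sequence on which $|dv|\to0$ and $\nabla^2v\le o(1)$. It gives $c_0\|v\|_\infty\le\|\mathcal Lv\|_\infty$ for any linear elliptic operator $\mathcal L$ with bounded coefficients and zeroth order coefficient at most $-c_0$. The difference of two solutions is annihilated by such an operator, which proves uniqueness. Solving Dirichlet problems on an exhaustion and applying the Schauder estimates, we also see that the linearization is an isomorphism $C_b^{k+2,\mu}\to C_b^{k,\mu}$ of bounded H\"older spaces for each $k$. By the implicit function theorem, solvability is an open condition and the solution is continuous in the data.

Now replace $f$ by $tf$ with $0\le t\le1$. For $t=0$ the solution is $u=0$. It remains to bound a solution in $C_b^\infty$ uniformly in $t$, with $|u-f|$ bounded away from $\delta$. Below, $C$ depends only on the data.

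Along an Omori sequence for $u-f$, the left hand side of \eqref{eq:pde} is at most $C+o(1)$. Since $\rho\ge\eta$, this bounds $h(\sup(u-f))$ from above. The infimum is treated in the same way. Hence $|u-f|\le\delta'$ for a uniform $\delta'<\delta$.

Next we use the identity $Z(\dv\xi)=\dv(\nabla_Z\xi)-\tr(\nabla\xi\circ\nabla Z)-\Ric(\xi,Z)$ with $Z=\nabla u$. Here $\nabla_Z\xi=P\nabla(r^2/2)$ and $\tr(\nabla\xi\circ\nabla Z)\ge0$. Differentiating \eqref{eq:pde} along $Z$ therefore gives
\[
\dv_\omega\bigl(P\nabla(r^2/2)\bigr)\ge(\Ric-\nabla^2\omega)(\xi,\nabla u)+h\,\langle\nabla\rho,\nabla u\rangle+\rho h'(r^2-r).
\]
Suppose that $r_0:=\sup r>1$ and take an Omori sequence for $r^2$. The left hand side is at most $o(1)$, and $\nabla\rho\to0$ because $\rho$ is a function of $r^2$. As $|\xi|<1$, we get $c_0r_0(r_0-1)\le Cr_0$. So $r$ is uniformly bounded. The interior H\"older estimate for the gradient and the Schauder estimates (Chapters 13 and 6 of \cite{GT}), applied on balls of a fixed radius, now bound all derivatives of $u$.
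\end{proof}

\begin{lem}\label{lem:loss}
The solution of \eqref{eq:pde} satisfies
\[
S(g_u,\omega_u)\ge S(g,\omega)-\frac{250\lambda}{\delta^2}\bigl(df(\xi)^2+\eta^2\bigr).
\]
\end{lem}
\begin{proof}
Nothing changes in the interior of $\{du=0\}$. By continuity, it suffices to consider a point where $du\ne0$. Regarding $\rho$ as a function of $\varphi$, we have
\[
0\le\varphi\frac{d\rho}{d\varphi}\le a\rho,\qquad\varphi\le\rho\le\eta^{-1/\lambda}(\varphi^2+\eta^2)^{1/2}=e\,(\varphi^2+\eta^2)^{1/2}.
\]
By \eqref{eq:pde},
\[
2\xi(\dv_\omega\xi)=2\varphi\frac{d\rho}{d\varphi}\,h\cdot\nu\varphi+2\rho\varphi h'\cdot(r-df(\nu)),
\]
and the first summand is at least $-(\nu\varphi)^2-a^2\rho^2h^2$. Since $1-a^2\ge1/\lambda$, Lemma \ref{lem:curv} yields
\[
S(g_u,\omega_u)-S(g,\omega)\ge\lambda^{-1}\rho^2h^2-2\rho\varphi h'\cdot(df(\nu)-r).
\]
This is nonnegative if $df(\nu)\le r$. Otherwise $0<df(\nu)-r\le1$. Then \eqref{eq:h} and $\varphi\le\rho$ show that the right hand side is at least
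\[
-\pi^2\lambda\delta^{-2}\rho\varphi\ge-e\pi^2\lambda\delta^{-2}(\varphi^2+\eta^2).
\]
If $r\le1/3$, then $\varphi\le\eta$. If $r>1/3$, then $df(\xi)=\varphi\,df(\nu)>\varphi/3$. In both cases $\varphi^2+\eta^2\le9(df(\xi)^2+\eta^2)$, and $9e\pi^2<250$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deform}]
We first describe one round of the construction. Start with a weighted metric $(g,\omega)$ and functions with $|df_i|_g\le1$. For $i=1,\dots,q$ in this order, solve \eqref{eq:pde} for $f_i$ and the current weighted metric, replace $f_i$ by the solution, and deform the weighted metric accordingly. The metrics increase, so Lemma \ref{lem:pde} applies at each step, and in the end all differentials have norm at most $1/2$.

Let $\xi_i$ be the vector field of the $i$-th step and let $g'$ be the last metric. By \eqref{eq:basic} we have $\sum\xi_i\otimes\xi_i=g^{-1}-g'^{-1}$. Taking the trace with respect to the initial metric $g$ gives
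\[
\sum_idf_i(\xi_i)^2\le\sum_i|\xi_i|_g^2\le n .
\]
Since $q\eta^2=1$ and $\lambda=\frac12\log q$, Lemma \ref{lem:loss} shows that $S$ drops by at most $125(n+1)\delta^{-2}\log q$. After rescaling the functions, a round thus halves a gradient bound $L$ and moves each function by at most $\delta$, at the cost of $125(n+1)L^2\delta^{-2}\log q$.

Starting from $(g_0,0)$, we perform rounds $j=0,1,\dots$ with $L_j=2^{-j}L$ and $\delta_j=\frac14(\frac34)^j\delta$ until the gradient bound is at most $\varepsilon$. The estimates follow from $\sum\delta_j\le\delta$ and $\sum L_j^2/\delta_j^2\le\frac{144}5L^2/\delta^2$. Continuity and equivariance follow from the continuity and uniqueness in Lemma \ref{lem:pde}.
\end{proof}

\section{Vanishing of the Dirac class}\label{sec:4}

The goal of this section is the following theorem. The action need not be free.

\begin{thm}\label{thm:vanish}
Let $W$ be a connected $n$-dimensional $\tau$-manifold without boundary. If $W$ has a $\Gamma$-invariant psc metric, then the image of $[W]$ in $\K_n^\tau(\uE\Gamma)$ is zero.
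\end{thm}

Let $g_0$ be such a metric, with $\Scal_{g_0}\ge2s_0>0$. Fix $o\in W$ and give $\Gamma$ the left invariant pseudometric $d(\gamma o,\gamma'o)$. Let $R$ be so large that every point of $W$ is within $R/2$ of $\Gamma o$, and put
\[
\Gamma_R:=\{\gamma\in\Gamma\mid d(o,\gamma o)\le2R\},\qquad b:=|\Gamma_R|,\qquad m:=8b^2,\qquad q:=mb .
\]
Volume comparison gives $\log q=O(R)$. We can therefore fix $R$ such that the loss in Theorem \ref{thm:deform}, for $L=20/R$ and $\delta=1/4$, is at most $s_0$.

\begin{defn}
A \emph{block} is a coset $v=\gamma K\subset\Gamma$ of a finite subgroup $K$ generated by a subset of $\Gamma_R$. Let $U_v$ be the open $R$-neighborhood of $v\cdot o$ in $W$. Let $X$ be the simplicial complex whose simplices are the sets of at most $m$ blocks for which the $U_v$ have a common point.
\end{defn}

Only finitely many subgroups $K$ occur. Hence $X$ is locally finite, and $\Gamma$ acts on it properly and cocompactly. We have no bound for the size of a block, but $\dim X<m$. Single elements are blocks, so an invariant partition of unity subordinate to the sets $U_{\{\gamma\}}$ defines a $\Gamma$-map $F_0\colon W\to X$.

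\begin{lem}\label{lem:family}
There is a constant $C$ with the following property. For every $\varepsilon>0$ there are $\Gamma$-equivariant continuous families of weighted metrics $(g_y,\omega_y)$ and of maps $F_y\colon W\to X$, parametrized by $y\in X$, such that
\begin{enumerate}
\item $S(g_y,\omega_y)\ge s_0$,
\item each barycentric coordinate of $F_y$ is $C\varepsilon$-Lipschitz for $g_y$,
\item the linear homotopy from $F_y$ to $F_0$ stays in $X$, and its coordinate at a block $v$ vanishes outside $U_v$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $H\subset\Gamma$ be a finite subgroup. Divide each orbit $H\gamma$ into the classes of the equivalence relation generated by $d\le2R$. The class of $\gamma$ is the block
\[
v(H,\gamma):=\gamma\,\langle\gamma^{-1}H\gamma\cap\Gamma_R\rangle .
\]
Each $H$-orbit is within $2R$ of at most $b-1$ others. So we can color the orbits with $b$ colors in such a way that any two distinct blocks $v(H,\gamma)$ of the same color are more than $2R$ apart. For each color $j$, mollifying a function of the distance gives an $H$-invariant $f_j\in C_b^\infty$ with $0\le f_j\le1$ and $|df_j|\le20/R$, which is $1$ within $R/2$ of the points $\gamma o$ of color $j$ and is $0$ at distance at least $4R/5$ from them.

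A vertex $z$ of the second barycentric subdivision $X''$ is a simplex of the first subdivision. Let $i(z)\in\{0,\dots,m-1\}$ be its dimension and $H_z$ its stabilizer, which fixes this simplex pointwise. The vertices of a simplex of $X''$ have distinct values of $i$, and their stabilizers form a chain under inclusion. Choose colorings and functions $f_{z,j}$ as above for $H=H_z$, first for one $z$ in each orbit and then for all $z$ by translation. This is consistent because the choices are $H_z$-invariant.

Let $t_z(y)$ be the barycentric coordinates of $y$ in $X''$, and put
\[
f^y_{i,j}:=\sum_{i(z)=i}\min\{1,2m\,t_z(y)\}\,f_{z,j}.
\]
At most one term is nonzero, so these $q$ functions satisfy $|df_{i,j}^y|\le20/R$. Order them lexicographically and apply Theorem \ref{thm:deform}. We get equivariant continuous families $(g_y,\omega_y)$ and $u^y_{i,j}$ satisfying (1), with $|u_{i,j}^y-f_{i,j}^y|\le1/4$ and $|du_{i,j}^y|_{g_y}\le\varepsilon$.

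For a block $v$, let $a_v(x,y):=0$ if $x\notin U_v$, and otherwise
\[
a_v(x,y):=\sum_{z,j}\Bigl(t_z(y)-\frac1{2m}\Bigr)_+\Bigl(u^y_{i(z),j}(x)-\frac12\Bigr)_+ .
\]
The sum is over the pairs $(z,j)$ for which $v$ is one of the blocks $v(H_z,\gamma)$ of color $j$. If the first factor of a term is nonzero, then $f^y_{i(z),j}=f_{z,j}$, so the second factor vanishes near $\partial U_v$. Hence $a_v$ is continuous, and it is $\varepsilon$-Lipschitz in $x$ for $g_y$. The first factors add up over $z$ to at least $1/2$, and for all $x,z$ there is a $j$ with $f_{z,j}(x)=1$. Thus $\sum_va_v\ge1/8$. Let $F_y(x)$ be the point with the barycentric coordinates $a_v/\sum_{v'}a_{v'}$.

We count the blocks with $a_v(x,y)\ne0$. Each has the form $v(H_z,\gamma)$ with $t_z(y)>0$ and $d(x,\gamma o)<R$. There are at most $b$ such elements $\gamma$. For each of them, the sets $\gamma^{-1}H_z\gamma\cap\Gamma_R$ form a chain of nonempty subsets of $\Gamma_R$, and so take at most $b$ values. Hence $F_y(x)$ has at most $b^2$ nonzero coordinates. This gives (2). Since $F_0(x)$ has at most $b$ nonzero coordinates and $b^2+b\le m$, it also gives (3).
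\end{proof}

\begin{lem}\label{lem:thick}
There are a proper cocompact $\Gamma$-manifold $Y$ without boundary and $\Gamma$-maps $\iota\colon X\to Y$ and $Y\to X$, such that $Y$ is $\Gamma$-equivariantly spin and $\dim Y$ is divisible by $8$.
\end{lem}
\begin{proof}
Let $Q$ be the orthonormal frame bundle of a bundle of rank $k$ over $X$ as in Lemma \ref{lem:LO}. Both $\Gamma$ and $\mathrm O(k)$ act freely on $Q$, and $Q/\Gamma$ is a finite $\mathrm O(k)$-CW complex. Hence $Q/\Gamma$ is an equivariant retract of a compact smooth $\mathrm O(k)$-manifold with boundary. Pull back the covering $Q\to Q/\Gamma$ to this manifold and divide by $\mathrm O(k)$. The result is a proper cocompact $\Gamma$-manifold $Y_0$ with $\Gamma$-maps $X\to Y_0\to X$. The bundle $TY_0^{\oplus8}$ has a canonical spin structure. So we can take for $Y$ the double of the disc bundle of $TY_0^{\oplus7}$, with corners smoothed.
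\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanish}]
As $Y$ maps to $\uE\Gamma$, it suffices to prove $(\iota F_0)_*[W]=0$ in $\K_n^\tau(Y)$.

The algebra $C_0(\sigma)$ is $\KKO^G$-equivalent to the Clifford algebra $\Cl(\sigma)$. Under this equivalence, $[W]$ is the class
\[
[D]\in\KKO^G\bigl(C_0(W)\otimes\Cl(\sigma),\Cl_{n+1}\bigr)
\]
of the Dirac operator of $W$ on the $\Cl_{n+1}$-linear spinor bundle of $TW\oplus\sigma$. The operator $D$ is $G$-invariant and anticommutes with Clifford multiplication by $\sigma$.

Let $\Theta\in\RKKO^G(Y;\R,C_0(Y))$ be the Thom class of the diagonal of $Y$. By Kasparov's Poincar\'e duality (Theorem 4.9 of \cite{Kas88}), the product with $\Theta$ is an isomorphism
\[
\KKO^G\bigl(C_0(Y)\otimes\Cl(\sigma),\Cl_{n+1}\bigr)\to\RKKO^G\bigl(Y;\Cl(\sigma),\Cl_{n+1}\bigr).
\]
Let $\mathbb S$ be the graded real spinor bundle of $Y$. Then $\Theta=[e^+]-[e^-]$ for two equivariant continuous families of projections $e^+(y',y)$ and $e^-(y)$ on $\mathbb S_y$. Here $e^+(\cdot,y)$ is the Bott projection on a small ball around $y$, and it equals $e^-(y)$ outside this ball.

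Pull the families of Lemma \ref{lem:family} back to $Y$, and let $D_y$ be the Dirac operator of $g_y$. After the usual identification of spinor bundles, the operators $D_y\colon H^1\to L^2$ depend continuously on $y$. The linear homotopy from $g_y$ to $g_0$ shows that this family has the same class as the constant family $D$. The homotopy of Lemma \ref{lem:family} (3) is proper on $W$, uniformly in $y$. Hence the dual of $(\iota F_0)_*[D]$ is the pairing of the family $(D_y)$ with $[p^+]-[p^-]$, where
\[
p_y^+(x):=e^+(\iota F_y(x),y),\qquad p_y^-:=e^-(y).
\]

For a compactly supported spinor $\psi$, the Lichnerowicz formula and an integration by parts give
\[
\|D_y\psi\|^2=\|\nabla\psi-\tfrac12d\omega_y\otimes\psi\|^2+\tfrac14\int_WS(g_y,\omega_y)|\psi|^2\ge\tfrac14s_0\|\psi\|^2 .
\]
So we may represent the class of $(D_y)$ by the odd symmetries $T_y:=D_y|D_y|^{-1}$. Since $T_y^2=1$, they form a cycle for the unitization of $C_0(W)$. The pairing is therefore the difference of the classes of the two families $p_y^\pm T_yp_y^\pm$, acting on the ranges of $p_y^\pm$ in $L^2\otimes\mathbb S_y$.

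The formula $T_y=\pi^{-1}\,\mathrm{p.v.}\!\int_\R(D_y+it)^{-1}dt$ shows that
\[
\|[T_y,\phi]\|\le2s_0^{-1/2}\,\mathrm{Lip}_{g_y}(\phi)
\]
for compactly supported Lipschitz functions $\phi$. The barycentric coordinates generate $C_0(X)$. By Lemma \ref{lem:family} (2), it follows that $\sup_y\|[T_y,\phi\circ F_y]\|\to0$ as $\varepsilon\to0$ for every $\phi\in C_0(X)$, uniformly on compact sets of such $\phi$. Now $X$, $Y$ and $e^\pm$ do not depend on $\varepsilon$, and $Y$ is cocompact. Hence $\|[T_y,p_y^\pm]\|\le1/2$ for all $y$ if $\varepsilon$ is small, and then $(p_y^\pm T_yp_y^\pm)^2\ge\frac34p_y^\pm$. Both families are thus uniformly invertible, $G$-equivariant and anticommute with Clifford multiplication by $\sigma$. Normalizing them gives degenerate cycles, so the pairing is zero.
\end{proof}

\section{Twisted spin bordism}\label{sec:5}

We turn to the construction of metrics. For a free $\Gamma$-complex $X$, let $\Omega_*^\tau(X)$ be the bordism group of $\tau$-manifolds without boundary with a $\Gamma$-map to $X$. It is a module over $\Omega_*^{\Spin}$, and the Dirac class defines a natural map
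\[
\alpha\colon\Omega_*^\tau(X)\otimes_{\Omega_*^{\Spin}}\KO_*\to\K_*^\tau(X).
\]
Hopkins and Hovey \cite{HH92} prove that the corresponding map for untwisted spin bordism of CW pairs is bijective.

\begin{thm}\label{thm:HH}
The map $\alpha$ is an isomorphism for every twist.
\end{thm}

Recall the $\KO$-Pontryagin classes $\pi^j$ of oriented stable bundles \cite{ABP66}. They come from the real virtual representations of $\SO(2m+1)$ with the characters $\sum\pi^jt^j=\prod_{i=1}^m(1+t(z_i+z_i^{-1}-2))$. Let $\pi^J$ range over the monomials in $\pi^1,\pi^2,\dots$, including $1$. On a finite complex almost all of them vanish. The next lemma is classical, and we recall its proof.

\begin{lem}\label{lem:BSpin}
Pairing with the $\pi^J$ gives an isomorphism $\KO_*(B\Spin)\to\bigoplus_J\KO_*$.
\end{lem}
\begin{proof}
The spectrum $\KU$ is the cofiber of the Hopf map on $\KO$, and the Hopf map is nilpotent. So it suffices to treat $\KU$. If $\mathsf G$ is $\SO(2m+1)$ or $\Spin(2m+1)$, then $R(\mathsf G)$ is a polynomial ring. The completion theorem \cite{AS69} and universal coefficients give $\KU_1(B\mathsf G)=0$ and $\KU_0(B\mathsf G)=\varinjlim_k\mathrm{Hom}(R(\mathsf G)/I^k,\Z)$, where $I$ is the augmentation ideal. As $R(\SO(2m+1))=\Z[\pi^1,\dots,\pi^m]$, the statement holds for $B\SO$.

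The map $R(\SO(2m+1))/I^k\to R(\Spin(2m+1))/I^k$ is injective, since it is a rational isomorphism of free abelian groups. Its finite cokernel $Q_{m,k}$ is generated as a module by the spin representation $\Delta_m$. It is a $2$-group, because $\Delta_m^2$ comes from $\SO(2m+1)$ and has dimension $4^m$. As $\Delta_{m+1}$ restricts to $2\Delta_m$, the map $Q_{m+l,k}\to Q_{m,k}$ is zero for large $l$. Hence $\KU_*(B\Spin)\cong\KU_*(B\SO)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HH}]
We regard the source and the target of $\alpha$ as functors $\mathsf F(Z)$ and $\mathsf K(Z)$ of the space $Z=X/\Gamma$ over $B\Gamma$. Let $B_\tau$ be the homotopy pullback of
\[
B\Gamma\longrightarrow K(\Z/2,2)\xleftarrow{\ w_2\ }B\SO ,
\]
where the first map classifies $G$. Thus $B_\tau\to B\Gamma$ is a fibration with fiber $B\Spin$. A lift of $Z\to B\Gamma$ to $B_\tau$ amounts to an oriented stable bundle over $Z$ whose pullback to $X$ has a $G$-equivariant spin structure with $c=-1$.

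First suppose that such a lift exists. We claim that $\alpha$ is bijective for $Z$. We may assume that $Z$ is finite, and represent the stable bundle by a vector bundle $V$ of rank $k$. For a manifold $N$ over $Z$, a $\tau$-structure on its $\Gamma$-cover is the same as a spin structure on $TN\oplus\sigma\oplus V$. Moreover, the Thom isomorphism of $V$ exchanges the summands $\pm$. Hence passing to disc bundles identifies $\Omega^\tau_n(X)$ and $\K_n^\tau(X)$ with the spin bordism and the $\KO$-homology of $(D(\sigma\oplus V),S(\sigma\oplus V))$ in degree $n+k+1$. This is compatible with Dirac classes, so the claim follows from \cite{HH92}.

For general $Z$, let $Z':=Z\times_{B\Gamma}B_\tau$, with projection $\varpi\colon Z'\to Z$. Consider
\[
\mathsf K(Z')\to\bigoplus_J\mathsf K(Z),\qquad x\mapsto\bigl(\varpi_*(x\cap\pi^J)\bigr)_J .
\]
This is a natural transformation of homology theories in $Z$. It is bijective for a point by Lemma \ref{lem:BSpin}, and hence for all $Z$. Restricting its inverse to the summand of the monomial $1$ gives a natural section $s\colon\mathsf K(Z)\to\mathsf K(Z')$ of $\varpi_*$. Since $\alpha$ is bijective for $Z'$, it is surjective for $Z$.

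Let $x\in\mathsf F(Z)$ satisfy $\alpha(x)=0$. The bundle $TN\oplus\sigma$ lifts any cycle $N\to Z$ to $Z'$, so $x=\varpi_*x'$ for some $x'\in\mathsf F(Z')$. Let $p_1,p_2$ be the projections of $(Z')'=Z'\times_ZZ'$, and put $y:=\alpha^{-1}s\alpha(x')\in\mathsf F((Z')')$. Then $p_{1*}y=x'$. The naturality of $s$ for the map $\varpi$ gives $\alpha(p_{2*}y)=s\alpha(x)=0$, so that $p_{2*}y=0$. As $\varpi p_1=\varpi p_2$, we conclude that $x=0$.
\end{proof}

Let $\mathcal P_n\subset\K_n^\tau(E\Gamma)$ be the subgroup of elements $\beta^{-k}[W]$, where $k\ge0$ and $W$ is a free $\tau$-manifold of dimension $n+8k$ without boundary that has an invariant psc metric.

\begin{cor}\label{cor:stable}
Let $M$ be as in Theorem \ref{thm:main} (1). If the image of $[\widetilde M]$ in $\K_n^\tau(E\Gamma)$ lies in $\mathcal P_n$, then $M$ is stably psc.
\end{cor}
\begin{proof}
Let $I$ be the kernel of the index $\Omega_*^{\Spin}\to\KO_*$, so that $\KO_*=(\Omega_*^{\Spin}/I)[B^{-1}]$. By Stolz \cite{Sto92}, every element of $I$ has a psc representative. By Theorem \ref{thm:HH}, for large $k$ the class of $\widetilde M\times B^k$ in $\Omega_*^\tau(E\Gamma)$ differs from a psc class by an element of $I\cdot\Omega_*^\tau(E\Gamma)$. So it has a psc representative.

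The group $\Omega_*^\tau(E\Gamma)$ is the bordism group of manifolds with a $B_\tau$-structure. The structure map $M\times B^k\to B_\tau$ is $2$-connected, since the universal cover of $B_\tau$ is $B\Spin$. The bordism theorem (\cite{GL80}; Theorem 2.1.1 of \cite{HJ20}) says that a closed manifold of dimension at least $5$ with a $2$-connected structure map has a psc metric if its bordism class has a psc representative.
\end{proof}

\section{The kernel of $\K_*^\tau(E\Gamma)\to\K_*^\tau(\uE\Gamma)$}\label{sec:6}

The last ingredient of Theorem \ref{thm:main} concerns the finite subgroups of $\Gamma$.

\begin{thm}\label{thm:kernel}
The kernel of $\K_n^\tau(E\Gamma)\to\K_n^\tau(\uE\Gamma)$ is contained in $\mathcal P_n$.
\end{thm}

An inclusion of subgroups can be checked one prime at a time. Until the end of the proof we fix a prime $p$ and localize all homology groups at $p$. The word ``generated'' refers to modules over $\Z_{(p)}[\beta^{\pm1}]$. Let $E_p$ be the universal space for the family of finite $p$-subgroups of $\Gamma$.

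\begin{lem}\label{lem:Ep}
The map $\K_*^\tau(E_p)\to\K_*^\tau(\uE\Gamma)$ is injective.
\end{lem}
\begin{proof}
It suffices to show that $\K_*^\tau(X\times E_p)\to\K_*^\tau(X)$ is injective for every finite proper $\Gamma$-complex $X$. Let $V$ be a bundle as in Lemma \ref{lem:LO}, of rank $k=p^lk'$ with $p\nmid k'$. The order of every stabilizer divides $k$. Using the Adams operation, consider the virtual bundle $\mathsf e:=\psi^{p^l}(\Lambda^{p^l}V)$.

Let $\gamma$ fix a point, and let $d$ be the order of $\gamma^{p^l}$, which is prime to $p$. The character of $\mathsf e$ at $\gamma$ is the coefficient of $t^{p^l}$ in $(1-(-t)^d)^{k/d}$. It is $0$ if $d>1$. If $d=1$ it is $\binom k{p^l}$, which is prime to $p$. So the restriction of $\mathsf e$ to a stabilizer $H$ is a unit times the characteristic function of the $p$-elements.

This function is the character of Dress's idempotent in the $p$-local Burnside ring \cite{Dre69}, which is a combination of orbits $H/H'$ with $H'$ a $p$-group. By Frobenius reciprocity it annihilates $\K_*^{\tau_H}(\pt,E_p)$. By induction over the cells of $X$, the cap product with $\mathsf e$ is nilpotent on $\K_*^\tau(X,X\times E_p)$. All stabilizers of $X\times E_p$ are $p$-groups, so the same cap product is bijective on $\K_*^\tau(X\times E_p)$. Hence the boundary map between these two groups is zero.
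\end{proof}

We call a $\tau$-manifold \emph{admissible} if its boundary is free and has an invariant psc metric. For a nontrivial finite $p$-subgroup $H$, let $E_{<H}$ be the universal $H$-space for the proper subgroups, and put $\Phi_*(H):=\K_*^{\tau_H}(\pt,E_{<H})$. The manifolds in the next proof are twisted versions of the lens spaces and lens space bundles used in \cite{RS95} and \cite{BGS97}.

\begin{lem}\label{lem:cyclic}
The group $\Phi_*(H)$ is a rational vector space. It is generated by the classes of admissible $\tau_H$-manifolds.
\end{lem}
\begin{proof}
Let $U$ be the sum of eight copies of the reduced real regular representation of $H$. The union of the spheres $S(U^{\oplus k})$ is a model for $E_{<H}$. By the Thom isomorphism, $\Phi_*(H)$ is obtained from $\K_*^{\tau_H}(\pt)$ by inverting the Euler class $e(U)\in RO(H)$. Its character is nonzero exactly at the generators of $H$. The augmentation ideal of a $p$-group is nilpotent modulo $p$, so $p$ acts invertibly on $\Phi_*(H)$. If $H$ is not cyclic, then $e(U)=0$ and $\Phi_*(H)=0$.

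Let $H$ be cyclic of order $d$ with generator $\gamma$. Let $\hat H\subset G$ be its preimage, which is abelian, and let $\hat\gamma$ be a lift of $\gamma$. Put $\zeta:=e^{2\pi i/d}$ and $\Bbbk:=\Q(\zeta+\zeta^{-1})$, and let $\chi$ be the character with $\chi(\gamma)=\zeta$. Set $m:=n$ if $w(\gamma)=1$, and $m:=n+1$ if $w(\gamma)=-1$. In the second case $S\sigma$ has no $H$-fixed point. So in both cases
\[
\Phi_n(H)=\bigl(\KO_m^{\hat H}(\pt)^-\otimes\Q\bigr)[e(U)^{-1}].
\]
This vanishes for odd $m$. For even $m$, complexification identifies $\KO_m^{\hat H}(\pt)\otimes\Q$ with the rational virtual characters that take values in $i^{m/2}\R$. On the summand $-$, the values at the lifts of generators of $H$ are Galois conjugate up to sign. Hence evaluation at $\hat\gamma$ is an injection
\[
\ev\colon\Phi_n(H)\to z\,\Q(\zeta)\cap i^{m/2}\R ,
\]
where $z$ is the value at $\hat\gamma$ of a fixed one-dimensional character with $c\mapsto-1$. The target has dimension at most one over $\Bbbk$.

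For a $\tau_H$-manifold $W$ with free boundary, the localization formula \cite{AS68} gives
\[
\ev[W]=\sum_{F\subset W^\gamma}\pm\int_F\hat A(F)\prod_j\frac1{2\sinh((x_j+i\vartheta_j)/2)} .
\]
Here $x_j$ and $\vartheta_j$ are the Chern roots and rotation angles of the normal bundle of the component $F$. This bundle is taken in $W$ if $w(\gamma)=1$, and in $W\times\sigma$ otherwise.

We use the $\tau_H$-manifolds $W=D(V)$, where $V$ is an equivariant complex bundle of rank at least $2$ over a closed $H$-manifold and $H$ acts freely on $S(V)$. Shrinking the fibers of $S(V)$ shows that they are admissible. For $j$ prime to $p$, we may add four copies of $\chi^j$ to $V$. This raises the dimension by $8$ and multiplies $\ev[W]$ by $\pm y_j$, where $y_j:=|1-\zeta^j|^{-4}$. The product of the $y_j$ over $j\in(\Z/d)^\times$ is $p^{-4}$, and $y_1$ has $[\Bbbk:\Q]$ distinct conjugates. Hence the $y_j$ generate $\Bbbk$ as a $\Z_{(p)}$-algebra. It therefore suffices to find one such $W$ with $\ev[W]\ne0$ in each degree modulo $8$ in which $\Phi_*(H)\ne0$.

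If $w(\gamma)=1$, let $Q$ be a point. If $w(\gamma)=-1$, let $Q=\R/\Z$ with $\gamma$ acting by $-1$, and give $Q\times\sigma$ the translation invariant spin structure. In this case the two fixed points contribute equally, because the translation by $1/2$ exchanges them and commutes with the lift of $\gamma$. Consider
\[
W_k:=Q\times D(\chi^{\oplus k}),\qquad k\ge2 .
\]
A lift $\tilde\gamma$ of $\gamma$ to the spin structure makes $W_k$ a $\tau_H$-manifold if the sign $\tilde\gamma^d$ agrees with $\hat\gamma^d\in\{1,c\}$. In that case $\ev[W_k]\ne0$.

If $d$ is odd, one of the two lifts has this property for every $k$, and all even $m$ modulo $8$ occur. If $d$ is even, increasing $k$ by one changes the sign of $\tilde\gamma^d$. So all $k$ of one parity are allowed, and they cover one even residue class of $m$ modulo $4$. For $d=2$ the other class does not contribute, since the line $z\Q$ lies in only one of $\R$ and $i\R$. For $d\ge4$, we take the same $k$ and the bundle $(TS^2\otimes_\C\chi)\oplus\chi^{\oplus(k-1)}$ over $Q\times S^2$. Its disc bundle is spin and has the same sign $\tilde\gamma^d$ as $W_k$. Its dimension is larger by $2$, and its value under $\ev$ is $\pm i\cot(\pi/d)\ev[W_k]\ne0$.
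\end{proof}

The passage to infinite groups uses the same products as L\"uck's equivariant Chern character \cite{Luc02}.

\begin{lem}\label{lem:gen}
Let $\F$ be a family of finite $p$-subgroups of $\Gamma$ with finitely many conjugacy classes. Then $\K_*^\tau(E_\F,E\Gamma)$ is generated by admissible $\tau$-manifolds with stabilizers in $\F$.
\end{lem}
\begin{proof}
There is nothing to prove if $\F=\{1\}$. Otherwise let $H$ be maximal in $\F$, and let $\F'$ be obtained by removing the conjugates of $H$. By induction and the exact sequence of a triple, it suffices to show that such manifolds generate $\K_*^\tau(E_\F,E_{\F'})$.

The homology theory $X\mapsto\K_*^\tau(X,X\times E_{\F'})$ vanishes on orbits with stabilizer in $\F'$, and its value on $\Gamma/H$ is $\Phi_*(H)$. Let $N$ be the normalizer of $H$. The points of $E_\F$ with stabilizer conjugate to $H$ form the subcomplex $\Gamma\times_N(E_\F)^H$, and $(E_\F)^H$ is a model for $E(N/H)$. Its skeleta give a spectral sequence
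\begin{equation}\label{eq:ss}
E^2_{s,t}=H_s(N/H;\Phi_t(H))\Longrightarrow\K_{s+t}^\tau(E_\F,E_{\F'}).
\end{equation}

Let $\hat H\subset G$ be the preimage of $H$, and let $Z\subset G$ consist of the elements that centralize $\hat H$ and act trivially on $\sigma$. Multiplication is a homomorphism $Z\times\hat H\to G$ whose kernel acts freely on $EZ$. The external product followed by induction defines a map
\begin{equation}\label{eq:prod}
\Omega_*^{\mathrm{fr}}(BZ)\otimes_\Z\Phi_*(H)\to\K_*^\tau(E_\F,E_{\F'}),
\end{equation}
where $\Omega^{\mathrm{fr}}_*$ is framed bordism. Since $\Phi_*(H)$ is rational, the source is $H_*(Z;\Phi_*(H))$ with trivial action on the coefficients.

The construction is natural for the skeleta of $EZ$. Hence it comes from a map of spectral sequences whose source degenerates and whose target is \eqref{eq:ss}. On $E^2$ this map is induced by $Z\to N/H$ and the identity of $\Phi_*(H)$. The homomorphism $Z\to N/H$ has finite kernel and its image has finite index, so the map on $E^2$ is surjective. It follows that \eqref{eq:ss} degenerates and that \eqref{eq:prod} is surjective.

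Let $\widetilde F$ be a $Z$-cover of a closed framed manifold, and let $W$ be an admissible $\tau_H$-manifold. The image of their product under \eqref{eq:prod} is the class of $\Gamma\times_{Z\times H}(\widetilde F\times W)$. This is an admissible $\tau$-manifold, and its stabilizers are conjugate to subgroups of $H$. Now apply Lemma \ref{lem:cyclic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
By Lemma \ref{lem:Ep}, an element of the kernel vanishes in $\K_n^\tau(E_p)$, and hence in $\K_n^\tau(E_\F)$ for some $\F$ as in Lemma \ref{lem:gen}. So it is the boundary of an element of $\K_{n+1}^\tau(E_\F,E\Gamma)$. By that lemma, it is a $\Z_{(p)}[\beta^{\pm1}]$-linear combination of boundaries of admissible manifolds. Thus it lies in the localization of $\mathcal P_n$ at $p$. This holds for every $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) If $M\times B^k$ has a psc metric, then $\beta^k\kappa(M)=0$ by Theorem \ref{thm:vanish} and \eqref{eq:bott}, and so $\kappa(M)=0$. Conversely, let $\kappa(M)=0$. The class of $\widetilde M$ in $\K_n^\tau(E\Gamma)$ lies in $\mathcal P_n$ by Theorem \ref{thm:kernel}, and Corollary \ref{cor:stable} applies.

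(2) Here the bordism theorem applies to oriented bordism of $B\Gamma$ twisted by the orientation character (Theorem 2.1.4 of \cite{HJ20}). This is a module over $\Omega_*^{\SO}$. The group $\Omega_8^{\SO}$ is generated by the psc manifolds $\C P^4$ and $\C P^2\times\C P^2$. Hence the class of $M\times B$ has a psc representative.
\end{proof}

The obstruction of Rosenberg and Stolz is the $G$-equivariant index of the Dirac operator of $\widetilde M$, taken in the $\KO$-theory of a graded twisted group $\mathrm C^*$-algebra. It is the image of $\kappa(M)$ under an assembly map $\mu_\tau$. In our description, $\mu_\tau$ is the summand $c=-1$ of the real Baum--Connes assembly map of $G$ with coefficients in a Clifford algebra of $\sigma$.

\begin{cor}\label{cor:GLR}
Let $M$ be a closed connected manifold with spin universal cover, and suppose that $\mu_{\tau(M)}$ is injective. Then $M$ is stably psc if and only if its twisted index vanishes. The hypothesis holds for every twist if $\pi_1(M)$ is finite, amenable or hyperbolic.
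\end{cor}
\begin{proof}
The first assertion is immediate from Theorem \ref{thm:main}. Amenability and hyperbolicity pass from $\Gamma$ to $G$. Such groups satisfy the Baum--Connes conjecture with coefficients by \cite{HK01} and \cite{Laf12}, and the real version follows from the complex one \cite{Sch04}.
\end{proof}

\begin{cor}\label{cor:asph}
Let $M$ and $N$ be closed connected manifolds, with $N$ aspherical. Then $M\times N$ is stably psc if and only if $M$ is.
\end{cor}
\begin{proof}
If $M$ is stably psc, then so is $M\times N$. For the converse we may assume that $\widetilde M$ is spin. Let $\Lambda=\pi_1(N)$, $d=\dim N$ and $\tau'=\tau(M\times N)$. Then $\uE\Gamma\times\widetilde N$ is a model for $\uE(\Gamma\times\Lambda)$, and $\tau'$ restricts to $\tau(M)$ on $\Gamma$. Collapsing the complement of a disc in $N$ gives a map
\[
\K_{n+d}^{\tau'}(\uE\Gamma\times\widetilde N)\to\K^{\tau'}_{n+d}\bigl(\uE\Gamma\times\Lambda\times(D^d,S^{d-1})\bigr)\cong\K_n^{\tau(M)}(\uE\Gamma).
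\]
It sends $\kappa(M\times N)$ to $\pm\kappa(M)$, so Theorem \ref{thm:main} applies.
\end{proof}

\begin{exmp}
Let $\Sigma$ be a homotopy $9$-sphere with nonzero index in $\KO_9\cong\Z/2$ \cite{Hit74}, and let $N$ be any closed aspherical manifold, not necessarily spin or orientable. All higher $\hat A$-genera of $\Sigma\times N$ vanish. By Corollary \ref{cor:asph}, it nevertheless has no psc metric, even stably.
\end{exmp}

\end{document}
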